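\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\spe}{\mathrm{sp}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\ls}[1]{(\!(#1)\!)}
\newcommand{\ps}[1]{[\![#1]\!]}

\begin{document}
\title[Universal generation of 1-cycles]{On the failure of universal generation for 1-cycles on Fano hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shen's secant line relations lead to the theorem that lines generate the Chow group of 1-cycles of a smooth complex cubic hypersurface over every extension of the ground field. We show that this fails in every higher degree, even if lines are replaced by all curves of bounded genus. A very general Fano hypersurface of degree at least four and of large dimension has a field extension over which the group of 1-cycles is infinite modulo 2 and modulo all curves of genus at most $g$, for every $g$. As applications, we find infinite torsion among the 1-cycles of hypersurfaces whose geometric Chow group of 1-cycles is $\Z$, and we show that these very general hypersurfaces are not stably birational to any smooth cubic hypersurface.
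\end{abstract}

\maketitle

\section{Introduction}
Let $X\subset\PP^{n+1}_\C$ be a smooth hypersurface of degree $d$ and dimension $n\geq 3$, and let $L$ be a field containing $\C$. This paper is concerned with generators of the group $\CH_1(X_L)$. For algebraically closed $L$ and Fano $X$, simple generators are known. Paranjape \cite{paranjape} proved that lines generate when $d=3$, and Shen \cite{shen1} deduced this from two explicit relations between curves and their secant lines. Tian and Zong \cite{tz} proved that rational curves generate on every smooth projective rationally connected variety, and that lines generate on $X$ when $d\leq n$.

Secant lines make sense over any field, and they lead to the following stronger result.

\begin{thm}[Shen \cite{shen2}]\label{shen}
Let $X$ be a smooth complex cubic hypersurface of dimension at least $3$ and let $F$ be its variety of lines. Then the universal line induces a surjection $\CH_0(F_L)\to\CH_1(X_L)$ for every field $L\supset\C$.
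\end{thm}

One says that lines \textit{universally} generate the 1-cycles. It is this form of the statement that matters for rationality questions: in \cite{shen2} it is used to relate the decomposition of the diagonal of $X$ to cycles on $F\times F$. One would like to have similar relations in higher degree. In view of \cite{tz}, one might hope that rational curves generate universally, or at least that curves of bounded genus do. We prove that this is false for every $d\geq4$.

The \textit{genus} of an integral curve over a field will mean the geometric genus of one of its geometric components. For a projective variety $V$ over a field, let $G_g(V)\subset\CH_1(V)$ be the subgroup generated by the curves of genus at most $g$, and put
$$
Q_g(V)=\CH_1(V)/G_g(V).
$$
Thus $Q_0(X_L)=0$ if $X$ is a cubic, and also if $X$ is Fano and $L$ is algebraically closed.

\begin{thm}\label{intro main}
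There is an integer $n_0$ such that the following hold for all $n\geq n_0$.\\
(a) Let $X\subset\PP^{n+1}_\C$ be a very general hypersurface of degree $d$, where $4\leq d\leq n+1$. Then there is a field $L\supset\C$ such that $Q_g(X_L)/2$ is infinite for every $g$.\\
(b) For every $d\geq4$ there are a smooth hypersurface $X\subset\PP^{n+1}_\C$ of degree $d$ and a finitely generated extension $L$ of $\C$ such that $Q_g(X_L)/2$ is infinite for every $g$.\\
If one only asks that $Q_0(X_L)\neq0$, then $n_0=5184$ works in both statements.
\end{thm}

The groups $Q_g(X_L)$ are stable birational invariants of $X$, see Proposition \ref{invariance}. This gives the second of the following applications.

\begin{cor}\label{intro cor}
Let $X$ and $L$ be as in (a) or (b) of Theorem \ref{intro main}.\\
(a) If $d(d+1)/2\leq n$, then $\CH_1(X_{\bar L})\cong\Z$, but the torsion subgroup of $\CH_1(X_L)$ is infinite.\\
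(b) $X$ is not stably birational to a smooth cubic hypersurface of any dimension.
\end{cor}

Theorem \ref{intro main} comes from a general construction, which transplants the 1-cycles of an arbitrary variety to a hypersurface of any degree $d\geq4$.

\begin{thm}\label{intro general}
Let $A$ be a complex projective variety. There is an integer $n_A$ with the following property. Let $n\geq n_A$, let $4\leq d\leq n+1$, and let $X\subset\PP^{n+1}_\C$ be very general of degree $d$. Then there are a field $L\supset\C$ and classes $z_C\in\CH_1(X_L)$, indexed by the integral curves $C\subset A$, such that for every $g$
$$
\sum z_{C_i}=0\ \text{ in } Q_g(X_L)/2
\quad\Longrightarrow\quad
\sum [C_i]=0\ \text{ in } Q_g(A)/2 .
$$
\end{thm}

We apply this to a hyperbolic cover of odd degree of a very general abelian threefold. By a theorem of Totaro \cite{totaro}, the 1-cycles of such an abelian threefold form an infinite group modulo 2.

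The construction is modeled on real geometry. If $\Sigma$ is the real affine variety $P_1=\cdots=P_s=0$ and $t$ is infinitesimal, then the finite real points of the hypersurface $\sum P_j^2=t$ form a thin tube around $\Sigma$, whatever the complex geometry of the hypersurface may be. Over $\C$ we replace the sum of squares by $\sum\mu_jP_j^2$, where the $\mu_j$ are distinct squarefree monomials in some of the coordinates $a_1,\ldots,a_r$. The role of the real points is then played by the points at which the symbol $\{a_1,\ldots,a_r\}$ is nonzero. We build an affine variety $\Sigma$ with a morphism to $A$ which behaves like a proper morphism as far as these points are concerned. A curve on the hypersurface can then be specialized to $\Sigma$ and pushed forward to $A$.

Several ingredients come from earlier work. Specialization over non-archimedean real closed fields was used to study 1-cycles by Benoist and Wittenberg \cite{bw}. Discarding the cycles on which a symbol vanishes is close to Vishik's isotropic Chow groups \cite{vishik}. The use of Pfister forms in this subject goes back to Colliot-Th\'el\`ene and Ojanguren \cite{cto}, and for hypersurfaces to Schreieder \cite{schreieder}. Recently Ottem \cite{ottem} proved the stable irrationality of very general quartic sixfolds. Hotchkiss \cite{hotchkiss}, for $d\geq5$, and B\"ohning, von Bothmer, Pirutka and Zhang \cite{bbpz}, for $d\geq4$, showed that very general hypersurfaces of arbitrarily large dimension have no decomposition of the diagonal. These are the closest results to ours. In particular, the stable irrationality contained in Corollary \ref{intro cor} is theirs, as is the discovery that the degree can stay fixed while the dimension grows. We do not use their theorems.

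\begin{rmk}
The bound $d\geq4$ is sharp by Theorem \ref{shen}. We make no attempt to optimize the dimension, and we prove nothing in small dimension. The field $L$ in Theorem \ref{intro main} (a) is not finitely generated. We also do not settle the main problem behind Theorem \ref{shen}, namely whether a very general cubic of dimension at least $4$ has a decomposition of the diagonal.
\end{rmk}

The paper is organized as follows. Section 2 recalls the complexes of symbols that we need. In Section 3 we construct the affine variety $\Sigma$, and in Section 4 we construct a tube around it using equations of degree four. Section 5 contains the main theorem (Theorem \ref{main theorem}), which compares the 1-cycles of the tube with those of $A$. In Section 6 we pass to very general hypersurfaces. Theorem \ref{intro main} and Corollary \ref{intro cor} are proved in Section 7.

\medskip
\textbf{Notations and conventions:}\\
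1. All fields contain $\C$; in particular $-1$ is a square;\\
2. Chow groups have integral coefficients, and $M/2$ stands for $M/2M$;\\
3. $k_*(E)$ is the Milnor $K$-theory modulo $2$ of a field $E$;\\
4. $\kappa(x)$ is the residue field of a point or of a valuation $x$;\\
5. A complex hypersurface is very general if it has an equation whose coefficients are algebraically independent over $\Q$.

\section{Complexes of symbols}
This section contains standard facts, stated in the form in which they will be used.

Let $a_1,\ldots,a_r$ be nonzero elements of a field $E$. The \textit{Pfister form} $\langle\!\langle a_1,\ldots,a_r\rangle\!\rangle$ is the diagonal quadratic form whose $2^r$ coefficients are the squarefree monomials in the $a_i$, including $1$. We need the following fact \cite{el}:
\begin{equation}\label{pfister}
\langle\!\langle a_1,\ldots,a_r\rangle\!\rangle\text{ is isotropic}
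\quad\Longrightarrow\quad
\{a_1,\ldots,a_r\}=0\text{ in }k_r(E).
\end{equation}

For a separated scheme $Z$ of finite type over a field, put
$$
C_p(Z)=\bigoplus_{\dim\overline{\{\eta\}}=p}k_*(\kappa(\eta)).
$$
There is a differential $\delta:C_p(Z)\to C_{p-1}(Z)$. If $y$ has codimension one in $\overline{\{\eta\}}$, then the component of $\delta$ from $\eta$ to $y$ is
\begin{equation}\label{differential}
\sum_w N_{\kappa(w)/\kappa(y)}\circ\partial_w .
\end{equation}
Here $w$ runs over the discrete valuations of $\kappa(\eta)$ given by the points over $y$ of the normalization of $\overline{\{\eta\}}$. The residue map $\partial_w$ factors through the completion of $\kappa(\eta)$ at $w$. The cokernel of $\delta$, from the $k_1$-part of $C_{p+1}(Z)$ to the $k_0$-part of $C_p(Z)$, is $\CH_p(Z)/2$.

Any morphism $\pi$ defines a map $\pi_*$. It is the norm on the summand of $\eta$ if $\kappa(\eta)$ is finite over $\kappa(\pi(\eta))$, and it is zero otherwise. The differential commutes with $\pi_*$ when $\pi$ is proper. It also commutes with restriction to an open subset and with multiplication by a symbol of units. See \cite[Sections 3 and 4]{rost}.

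Now let $\mathscr{Z}$ be quasi-projective over $\ell\ps{t}$, where $\ell$ is a field. Formula \eqref{differential} still defines a differential on the excellent scheme $\mathscr Z$, see \cite[Section 49]{ekm}. Its components from the generic fiber to the special fiber give a map
$$
\partial_t:C_p(\mathscr{Z}_{\ell\ls{t}})\to C_p(\mathscr{Z}_\ell),
$$
which commutes with $\delta$ because $\delta^2=0$ on $\mathscr Z$. We put $\spe_t(\xi)=\partial_t(\{t\}\cdot\xi)$. This map also commutes with $\delta$. On $k_0$-parts it is the reduction modulo 2 of the specialization of cycles \cite[20.3]{fulton}.

\begin{lem}\label{genus}
Let $\Gamma$ be an integral curve of genus at most $g$.\\
(a) Every curve dominated by $\Gamma$ has genus at most $g$.\\
(b) If $\Gamma$ lies in the generic fiber of $\mathscr Z$, then every component of the special fiber of its closure has genus at most $g$.
\end{lem}
\begin{proof}
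Part (a) is clear. For (b) we may assume that $\mathscr Z$ is projective. Taking the closure commutes with finite extensions of the base. So we may also assume that $\Gamma$ is geometrically integral and that its normalization has a regular semistable model. The components of the special fiber of this model have genus at most $g$. After a sequence of blow-ups at closed points, which only adds curves of genus $0$, the model maps onto the closure of $\Gamma$. Now apply (a).
\end{proof}

\section{The affine variety associated to a projective variety}
Let $A\subset\PP^{N-1}_\C$ be a projective variety, where $N\geq2$, and let $T_1,\ldots,T_N$ be the homogeneous coordinates. Embed $A$ by the quadratic Veronese map $z_{ij}=T_iT_j$, and fix homogeneous generators $f_1,\ldots,f_c$ of the ideal of the image. Let $r\geq N$ and let $u$ be an indeterminate.

\begin{defn}
Let $Y$ be the affine scheme over $\C(u)$ with coordinates $a_0,\ldots,a_r,p$ and equations
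\begin{equation}\label{eq Y}
a_0a_1\cdots a_r=1,\qquad p^2=u^{-2}+a_0+a_1+\cdots+a_r .
\end{equation}
Let $\Sigma=\Sigma(A,r)$ be the affine scheme obtained by adding the coordinates $z_{ij}$ and the equations
\begin{equation}\label{eq Sigma}
a_1z_{11}+\cdots+a_Nz_{NN}=1,\qquad f_1(z)=\cdots=f_c(z)=0 .
\end{equation}
We write $\sigma$ for the symbol $\{a_1,\ldots,a_r\}$.
\end{defn}

Put $\psi=a_1T_1^2+\cdots+a_NT_N^2$. The formulas $z_{ij}=T_iT_j/\psi$ identify $\Sigma$ with the open subset $\psi\neq0$ of $Y\times A$. Let $\pi:\Sigma\to A_{\C(u)}$ be the projection. It is not proper, but $\sigma$ vanishes at infinity in the following sense.

\begin{lem}\label{infinity}
Let $\ell\supset\C(u)$ be a field and let $\eta$ be a point of $\Sigma_\ell$. Let $v$ be a discrete valuation of $\kappa(\eta)$ which is trivial on $\ell$ and has no center on $\Sigma_\ell$. Then $\sigma$ vanishes over the completion $E$ of $\kappa(\eta)$ at $v$.
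\end{lem}
\begin{proof}
By \eqref{pfister}, it is enough to find a subform of $\langle\!\langle a_1,\ldots,a_r\rangle\!\rangle$ which is isotropic over $E$.

Suppose first that some $a_i$ is not a unit for $v$. The product of $a_0,\ldots,a_r$ is $1$, so $v(a_j)<0$ for some $j$. Since $v(u)=0$, Hensel's lemma gives $1+u^{-2}a_j^{-1}=b^2$ with $b\in E^*$. Then \eqref{eq Y} reads
$$
p^2=a_jb^2+\sum_{i\neq j}a_i .
$$
Hence $\langle1,a_0,a_1,\ldots,a_r\rangle$ is isotropic. Up to a square, $a_0$ is the monomial $a_1\cdots a_r$. As $r\geq2$, this form is a subform of the Pfister form.

Suppose next that all the $a_i$ are units. Then $p$ is integral. Scale the coordinates $T_i$ of $\pi(\eta)$ so that they are integral and one of them is a unit. If $\psi$ were a unit, then all the $z_{ij}$ would be integral and $v$ would have a center on $\Sigma_\ell$. So $\psi$ reduces to zero, and $\langle a_1,\ldots,a_N\rangle$ is isotropic over $\kappa(v)$. By Hensel's lemma it is isotropic over $E$.
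\end{proof}

\begin{prop}\label{push}
For every field $\ell\supset\C(u)$, the groups $\sigma\cdot C_p(\Sigma_\ell)$ form a subcomplex of $C_*(\Sigma_\ell)$, and
$$
\pi_*:\sigma\cdot C_*(\Sigma_\ell)\to C_*(A_\ell)
$$
commutes with $\delta$.
\end{prop}
\begin{proof}
The first statement holds because the $a_i$ are units on $\Sigma$. Let $\bar Y$ be a projective closure of $Y$, so that $\Sigma$ is open in $\bar Y\times A$. Consider extension by zero from $C_*(\Sigma_\ell)$ to $C_*((\bar Y\times A)_\ell)$. Its failure to commute with $\delta$ is a sum of terms \eqref{differential} with $y\notin\Sigma_\ell$. By Lemma \ref{infinity}, these terms vanish on multiples of $\sigma$. The proposition follows, since the projection from $(\bar Y\times A)_\ell$ to $A_\ell$ is proper.
\end{proof}

\section{Tubes of degree four}
We now look for a hypersurface which is a tube around $\Sigma$. Even if the equations $P_j$ of $\Sigma$ are quadratic, the polynomial $\sum\mu_jP_j^2$ has degree larger than four. We will lower the degree of each term by using the equations that precede it.

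\subsection{Quartic presentations}
\begin{defn}\label{presentation}
Let $S$ be a polynomial ring over $\C(u)$ in $n+1$ variables, among which are $a_1,\ldots,a_r$. A \textit{quartic presentation} of $\Sigma$ in $\A^{n+1}=\Spec S$ is a sequence of triples $(P_j,\mu_j,H_j)$, $j=1,\ldots,s$, of elements of $S$ with the following properties:\\
(i) $S/(P_1,\ldots,P_s)$ is identified with the coordinate ring of $\Sigma$, compatibly with $a_1,\ldots,a_r$;\\
(ii) the $\mu_j$ are pairwise distinct squarefree monomials in $a_1,\ldots,a_r$;\\
(iii) $\deg H_j\leq4$ and $H_j\equiv\mu_jP_j^2$ modulo $(P_1,\ldots,P_{j-1})$.\\
We call $\mu_j$ the \textit{weight} of the equation $P_j=0$.
\end{defn}

\begin{prop}\label{existence}
There is an integer $n_A$ with the following property. For every $n\geq n_A$ there are an integer $r\geq N$ and a quartic presentation of $\Sigma(A,r)$ in $\A^{n+1}$ for which $\Sigma(A,r)$ lies in a coordinate subspace of dimension at most $n/2$. If $A$ is a smooth plane cubic, one can take $n_A=5184$.
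\end{prop}
\begin{proof}
Call an equation \textit{elementary} if it has the form $y=xx'$, where $x$, $x'$ and $y$ have degree at most $1$. We build the presentation one elementary equation at a time, using the following rule.

\smallskip
\textit{Rule.} Let $c,c'\in\{1,a_1,\ldots,a_r\}$ be such that $cc'$ is squarefree and has not yet been used as a weight. Suppose that, modulo the equations already imposed, $cx\equiv\xi$ and $c'x\equiv\xi'$ with $\xi$ and $\xi'$ of degree at most $1$. Then $y=xx'$ can be imposed with weight $cc'$.

\smallskip
\noindent Indeed, the polynomial
$$
H=cc'y^2-2c'\xi x'y+\xi\xi'x'^2
$$
has degree at most $4$ and is congruent to $cc'(y-xx')^2$.

Any system of equations can be made elementary, without changing the coordinate ring, by introducing variables for partial products. In this way \eqref{eq Y} becomes a system of $r+1$ elementary equations in $2r+1$ variables. The system \eqref{eq Sigma} becomes at most $e$ elementary equations in $a_1,\ldots,a_N$ and at most $e$ further variables, the $z_{ij}$ included. Here $e\geq N$ is independent of $r$.

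Let $h_0\geq9$ be an integer with $e+1\leq4h_0^2-2h_0$, and put $n_A=64h_0^2$. For $n\geq n_A$ set
$$
h=\lfloor\sqrt n/8\rfloor\geq h_0,\qquad q=4h,\qquad r=qh=4h^2 .
$$
In particular $N\leq e<r$. Divide $a_1,\ldots,a_r$ into $q$ blocks $I_1,\ldots,I_q$ of $h$ consecutive variables. Let $b_i$ be the first variable of $I_{i+1}$, where $I_{q+1}=I_1$.

\smallskip
\textit{Step 1.} For $j=1,\ldots,r$ in turn, we introduce a new variable $y_j$ and impose
$$
y_j=b_ia_j,\qquad\text{where }a_j\in I_i .
$$
For $j=1$ apply the rule with $c=c'=1$. For $j\geq2$, let $I_i$ be the block of $a_{j-1}$. Apply the rule with $c=1$, $c'=a_{j-1}$ and $x=b_i$. This is allowed since $c'x\equiv y_{j-1}$. If $a_j\in I_i$, take $x'=a_j$. Otherwise $a_j=b_i\in I_{i+1}$, and we take $x'=b_{i+1}$. The weights used are $1,a_1,\ldots,a_{r-1}$.

\smallskip
\textit{Step 2.} We impose the elementary equations of $\Sigma$. Their number is at most
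$$
r+1+e\leq8h^2-2h=\binom q2 ,
$$
so we can assign to them distinct pairs $\{i,i'\}\subset\{1,\ldots,q\}$. Let $y=xx'$ be one of these equations and let $\{i,i'\}$ be its pair.

Introduce a new variable $\xi$ and impose $\xi=b_ix$ with a weight $a_ja_l$, where $a_j$ and $a_l$ are distinct variables of $I_i$. The rule applies because $a_jb_i\equiv y_j$ and $a_lb_i\equiv y_l$. The index $i$ occurs in at most $q-1$ pairs, and $\binom h2\geq q$ since $h\geq9$. Hence an unused weight of this kind is always available. In the same way, introduce $\xi'$ and impose $\xi'=b_{i'}x$. The rule now allows us to impose $y=xx'$ with weight $b_ib_{i'}$. This weight is new, because $b_i$ and $b_{i'}$ lie in different blocks and each pair is used once.

The number $m$ of variables introduced so far satisfies
$$
m\leq(2r+1+e)+r+2(r+1+e)=5r+3(e+1)\leq8r=32h^2\leq n/2 .
$$

\smallskip
\textit{Step 3.} Introduce $n+1-m$ further variables $w_k$ and impose $w_k=0$. As weights we use products $\mu=a_ja_l$ of variables in different blocks, neither of which is first in its block. We take $H=\mu w_k^2$. None of these weights has been used, and their number is
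$$
\binom q2(h-1)^2\geq64(h+1)^2\geq n+1 .
$$

Each variable introduced in the three steps is defined by one equation in terms of earlier variables. So the quotient ring is the coordinate ring of $\Sigma$, and $\Sigma$ lies in the $m$-dimensional subspace $w=0$.

If $A$ is a smooth plane cubic, there are six variables $z_{ij}$, and the ideal of the Veronese image is generated by nine quadrics. Introducing the 21 quadratic monomials in the $z_{ij}$ and the three products $a_iz_{ii}$ shows that $e=34$ works. So we can take $h_0=9$.
\end{proof}

\subsection{The tube associated to a presentation}
Fix $n\geq n_A$, a presentation as in Proposition \ref{existence}, and a degree $d\geq4$. Let $w_1,\ldots,w_{n+1-m}$ be the coordinates cutting out the subspace that contains $\Sigma$, where $m\leq n/2$. Let $t$ be a new indeterminate and put $\nu_j=2^{s-j}$. Consider
\begin{equation}\label{tube}
F=\sum_{j=1}^s t^{-2\nu_j}H_j+\sum_k w_kG_k ,
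\end{equation}
where the $G_k$ are polynomials of degree $d-1$ with coefficients in $\C$. We also write $F$ for the homogenization of degree $d$.

\begin{lem}\label{smooth}
For a general choice of the $G_k$, the hypersurface $F=0$ in $\PP^{n+1}_{\C(u,t)}$ is smooth. It contains $\Sigma_{\C(u,t)}$.
\end{lem}
\begin{proof}
The $H_j$ and the $w_k$ vanish on $\Sigma$, which gives the second statement. The complex points of an affine space are Zariski dense over any extension field. So for the first statement we may let the $G_k$ have coefficients in an algebraic closure of $\C(u,t)$.

Let $\PP^m$ be the subspace $w=0$. At a point outside $\PP^m$, the forms $\sum w_kG_k$ have arbitrary 1-jets, so being singular there imposes $n+2$ conditions. At a point of $\PP^m$, the vanishing of the derivatives $\partial F/\partial w_k$ imposes $n+1-m>m$ conditions. A dimension count finishes the proof.
\end{proof}

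\begin{defn}
Fix such a choice. The smooth hypersurface $X_0=\{F=0\}$ over $\C(u,t)$ is the \textit{tube} of degree $d$ around $\Sigma$. Let $U\subset\A^{n+1}_\C$ be the open subset $a_1\cdots a_r\neq0$.
\end{defn}

Note that $\Sigma$ is closed in $U_{\C(u)}$. The next lemma is the reason for the word ``tube''.

\begin{lem}\label{support}
Let $R\supset\C(u)[t]$ be a discrete valuation ring with valuation $v$, and assume $v(t)>0$. Let $x\in U(R)$ satisfy $F(x)=0$, and let $\bar x\in U(\kappa(v))$ be its reduction. If $\sigma(\bar x)\neq0$ in $k_r(\kappa(v))$, then $\bar x$ lies on $\Sigma$.
\end{lem}
\begin{proof}
All polynomials below are evaluated at $x$. Put $R_j=t^{-\nu_j}P_j$ and $\theta=\min_j v(R_j)$. It is enough to show that $\theta\geq0$, since then $v(P_j)>0$ for all $j$. Suppose that $\theta<0$.

By \eqref{pfister}, the Pfister form is anisotropic over $\kappa(v)$. By (ii) of Definition \ref{presentation}, so is $\langle\mu_1,\ldots,\mu_s\rangle$. Hence
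$$
v\Big(\sum_j\mu_jR_j^2\Big)=2\theta .
$$
By (iii) we can write $H_j=\mu_jP_j^2+\sum_{i<j}B_{ij}P_i$ with $B_{ij}\in S$. The equation $F=0$ becomes
$$
-\sum_j\mu_jR_j^2=\sum_{i<j}t^{\nu_i-2\nu_j}B_{ij}R_i+\sum_kw_kG_k .
$$
For $i<j$ we have $\nu_i\geq2\nu_j$. So the right hand side has valuation at least $\theta$. This is a contradiction, as $\theta>2\theta$.
\end{proof}

\section{1-cycles on a tube}
We keep the notation of the previous section. Put $\ell_0=\C\ls{\alpha_1}\cdots\ls{\alpha_r}$. For an integer $M\geq1$, put
$$
\ell_M=\ell_0\ls{u^{1/M}},\qquad L_M=\ell_M\ls{t^{1/M}},\qquad L_\infty=\bigcup_M L_M .
$$
The formulas
$$
a_i=\alpha_i\ \ (1\leq i\leq r),\qquad a_0=(\alpha_1\cdots\alpha_r)^{-1},\qquad
p=u^{-1}\big(1+u^2(a_0+\cdots+a_r)\big)^{1/2}
$$
define a point $y_0\in Y(\ell_1)$. Let $\beta\in\ell_1$ be its $p$-coordinate.

Let $C\subset A$ be an integral curve, and put
$$
C^\circ=(\{y_0\}\times C)\cap\Sigma_{\ell_1}.
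$$
This is closed in $\Sigma_{\ell_1}$, hence in $U_{\ell_1}$. The form $\sum\alpha_iT_i^2$ has no nontrivial complex zero, so $\pi$ identifies $C^\circ$ with a dense open subset of $C_{\ell_1}$.

\begin{defn}
We denote by $Z_C\subset X_{0,L_1}$ the closure of $(C^\circ)_{L_1}$.
\end{defn}

The curve $Z_C$ is birational to $C_{L_1}$. It is defined over the subfield $\C(u,t,\alpha_1,\ldots,\alpha_r,\beta)$ of $L_1$.

\begin{thm}\label{main theorem}
For every $M\geq1$ there is a homomorphism
$$
\rho_M:\CH_1(X_{0,L_M})/2\to\CH_1(A)/2
$$
with the following properties.\\
\indent(a) $\rho_M[Z_C]=[C]$ for every integral curve $C\subset A$.\\
\indent(b) If $\Gamma\subset X_{0,L_M}$ is an integral curve of genus at most $g$, then $\rho_M[\Gamma]$ is a sum of classes of curves of genus at most $g$.
\end{thm}

\begin{cor}\label{relations}
Let $L$ be a subfield of $L_\infty$ containing $\C(u,t,\alpha_1,\ldots,\alpha_r,\beta)$. If $\sum[Z_{C_i}]=0$ in $Q_g(X_{0,L})/2$, then $\sum[C_i]=0$ in $Q_g(A)/2$.
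\end{cor}

\begin{proof}[Proof of Theorem \ref{main theorem}]
Write $\ell=\ell_M$, $L=L_M$, $t'=t^{1/M}$ and $u'=u^{1/M}$. Let $\lambda$ be the composition
$$
C_*(X_{0,L})\longrightarrow C_*(X_{0,L}\cap U_L)\longrightarrow C_*(U_L)
\xrightarrow{\ \spe_{t'}\ }C_*(U_\ell)\xrightarrow{\ \sigma\ }C_*(U_\ell).
$$
The maps are restriction to an open subset, push-forward along a closed immersion, specialization on the scheme $U_{\ell\ps{t'}}$, and multiplication by a symbol of units. Each of them commutes with $\delta$.

We claim that the image of $\lambda$ lies in $\sigma\cdot C_*(\Sigma_\ell)$. Let $\eta$ be a point of $X_{0,L}\cap U_L$ and let $\xi\in k_*(\kappa(\eta))$. By \eqref{differential} and the projection formula, the component of $\lambda(\xi)$ at a point $y\in U_\ell$ is
$$
\sigma\cdot\sum_vN_{\kappa(v)/\kappa(y)}\,\partial_v(\{t'\}\cdot\xi)
=\sum_vN_{\kappa(v)/\kappa(y)}\big(\sigma\cdot\partial_v(\{t'\}\cdot\xi)\big).
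$$
Here each $v$ is a discrete valuation of $\kappa(\eta)$ centered at $y$. Its valuation ring $R$ contains $\ell\ps{t'}$, and $\eta$ extends to a point of $U(R)$ on which $F$ vanishes and whose reduction lies over $y$. If $y\notin\Sigma_\ell$, then Lemma \ref{support} shows that $\sigma=0$ over every $\kappa(v)$, so the component is zero. If $y\in\Sigma_\ell$, then the component is a multiple of $\sigma$. This proves the claim.

By Proposition \ref{push}, the map $\pi_*\circ\lambda:C_*(X_{0,L})\to C_*(A_\ell)$ commutes with $\delta$. Since $A$ is defined over $\C$, we can continue with
$$
C_*(A_\ell)\xrightarrow{\ \spe_{u'}\ }C_*(A_{\ell_0})
\xrightarrow{\ \partial_{\alpha_r}\ }\cdots\xrightarrow{\ \partial_{\alpha_1}\ }C_*(A).
$$
The total composition is a map of complexes $C_*(X_{0,L})\to C_*(A)$. It preserves the degree of symbols, since $\sigma$ raises the degree by $r$ and the last $r$ maps each lower it by one. It therefore induces a homomorphism $\rho_M$ on 1-cycles modulo $2$ and modulo rational equivalence.

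To prove (a), note that $Z_C\cap U_L=(C^\circ)_L$, whose closure in $U_{\ell\ps{t'}}$ is $(C^\circ)_{\ell\ps{t'}}$. So $\spe_{t'}$ sends it to $[(C^\circ)_\ell]$. On this curve $a_i=\alpha_i$, and $\pi$ is birational onto $C_\ell$. Hence
$$
\pi_*\lambda[Z_C]=\{\alpha_1,\ldots,\alpha_r\}\cdot[C_\ell].
$$
The map $\spe_{u'}$ sends this to $\{\alpha_1,\ldots,\alpha_r\}\cdot[C_{\ell_0}]$, and the $r$ residue maps send the latter to $[C]$.

For (b), consider the chains of dimension one which are supported on curves of genus at most $g$. By Lemma \ref{genus}, every map in the construction preserves this property.
\end{proof}

\begin{proof}[Proof of Corollary \ref{relations}]
The relation involves finitely many curves, surfaces and rational functions. All of them are defined over $L_M$ for some $M$, so the relation holds in $Q_g(X_{0,L_M})/2$. Now apply $\rho_M$.
\end{proof}

\section{Very general hypersurfaces}
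In this section we assume that $d\leq n+1$. Then $X_0$ is Fano, hence geometrically rationally connected \cite[V.2.13]{kollar}. The curves $Z_C$ need not deform with $X_0$, but they do once rational curves are attached to them. The following lemma is the comb construction of \cite[Section 2]{ghs}. Its use over fields which are not algebraically closed follows Koll\'ar \cite{kollar2}.

\begin{lem}\label{comb}
Let $E$ be a complete discretely valued field. Let $V$ be a smooth projective geometrically rationally connected variety over $E$ of dimension at least $3$, and let $D\subset V$ be a smooth geometrically irreducible curve. Then there is a nodal curve $D'=D\cup R\subset V$, defined over $E$, such that $R_{\bar E}$ is a disjoint union of smooth rational curves and $\mathrm{H}^1(D',\mathscr N_{D'/V})=0$.
\end{lem}
\begin{proof}
We first work over $\bar E$. By \cite[II.3 and IV.3]{kollar}, there is a family of smooth very free rational curves, parameterized by a smooth irreducible quasi-projective variety $T$, with the following properties. Each member meets $D$ in exactly one point, and transversally. The point and the normal direction of a general member are general. A general member is disjoint from any given curve other than $D$.

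Let $D'$ be the union of $D$ and $k$ general members. Then $\mathscr N_{D'/V}|_D$ is obtained from $\mathscr N_{D/V}$ by allowing simple poles at $k$ general points in general directions, see \cite[Section 2]{ghs}. By Serre duality, each such modification lowers $h^1$ as long as it is positive. So $\mathrm H^1(D,\mathscr N_{D'/V}|_D)=0$ for $k$ large. The restriction of $\mathscr N_{D'/V}$ to each attached curve is globally generated, so its twist by $\calO(-1)$ has no $\mathrm H^1$. It follows that $\mathrm H^1(D',\mathscr N_{D'/V})=0$. This remains true if we attach further general members of any families with the same properties.

Choose a finite extension $E'/E$ over which the family is defined and $T$ has a rational point. The Weil restriction of $T^k$ from $E'$ to $E$ is smooth, is geometrically irreducible and has an $E$-point. By the implicit function theorem its $E$-points are Zariski dense. Over $\bar E$ it is the product of the conjugates of $T^k$. Hence a general $E$-point gives a Galois stable collection of rational curves with the required properties.
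\end{proof}

\begin{proof}[Proof of Theorem \ref{intro general}]
Let $k_0\subset\C$ be a countable subfield such that $F$ has coefficients in $k_0(u,t)$. Let $F'$ be a form of degree $d$ whose coefficients are complex numbers algebraically independent over $k_0$. For a new indeterminate $\tau$, the equation $F+\tau F'=0$ defines a smooth projective scheme $\mathscr X$ over $L_1\ps{\tau}$ with special fiber $X_{0,L_1}$. Put
$$
\Omega'=\bigcup_M\C\ls{u^{1/M}}\ls{t^{1/M}}\ls{\tau^{1/M}},\qquad
L=\bigcup_ML_M\ls{\tau^{1/M}}\supset\Omega'.
$$
The field $\Omega'$ is algebraically closed and has the cardinality of $\C$. The coefficients of $F+\tau F'$ lie in $\Omega'$ and are algebraically independent over $\Q$. So there is an isomorphism $\C\cong\Omega'$ which takes an equation of the given very general hypersurface $X$ to $F+\tau F'$. We view $L$ as an extension of the ground field of $X$ through this isomorphism. Then $X_L=\mathscr X_L$.

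Let $C\subset A$ be an integral curve and let $D$ be the normalization of $Z_C$. It is the base change of a smooth complex curve, so it embeds in $\PP^3_{L_1}$. This gives an embedding of $D$ in $V=X_{0,L_1}\times\PP^3$. Let $D'$ be the curve given by Lemma \ref{comb}. The relative Hilbert scheme of $\mathscr X\times\PP^3$ is smooth over $L_1\ps{\tau}$ at $[D']$. So $D'$ extends to a flat family of curves $\mathscr D\subset\mathscr X\times\PP^3$ over $L_1\ps{\tau}$. Let $z_C\in\CH_1(X_L)$ be the push-forward of the class of its generic fiber.

Suppose that $\sum z_{C_i}=0$ in $Q_g(X_L)/2$. This relation holds over $L_M\ls{\tau^{1/M}}$ for some $M$. Apply the specialization map
$$
\CH_1\big(\mathscr X_{L_M\ls{\tau^{1/M}}}\big)\to\CH_1(X_{0,L_M}).
$$
It preserves the subgroups $G_g$ by Lemma \ref{genus}. It sends $z_C$ to the push-forward of $[D']$, which is $[Z_C]$ plus a sum of curves of genus $0$. Hence $\sum[Z_{C_i}]=0$ in $Q_g(X_{0,L_M})/2$, and Corollary \ref{relations} finishes the proof.
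\end{proof}

\section{Curves of bounded genus and stable birational geometry}
It remains to choose $A$. We use the theorem of Totaro \cite{totaro} that $\CH_1(B)/2$ is infinite for a very general principally polarized complex abelian threefold $(B,\Theta)$.

\begin{prop}\label{threefold}
There is a smooth complex projective threefold $A$ such that $Q_g(A)/2$ is infinite for every $g$.
\end{prop}
\begin{proof}
Let $B$ be as above; it is simple. Let $(E_0,o)$ be an elliptic curve, and let $A\subset B\times E_0$ be a general member of the very ample linear system $|\calO(3\Theta)\boxtimes\calO(5o)|$. It is smooth and irreducible. Five general sections of $\calO(3\Theta)$ have no common zero, so $A$ contains no fiber of the projection to $B$. Thus $f:A\to B$ is finite and flat of degree $5$. Since $f_*f^*=5$, the group $\CH_1(A)/2$ is infinite.

The only proper nonzero abelian subvarieties of $B\times E_0$ are the two factors, and $A$ contains no translate of either. By Green's theorem \cite{green}, a subvariety of an abelian variety which contains no translate of a nonzero abelian subvariety is Kobayashi hyperbolic. By \cite[Theorem 2.1]{demailly}, there is then an $\epsilon>0$ such that every integral curve $C\subset A$ of genus $g(C)$ satisfies
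$$
2g(C)-2\geq\epsilon\deg C .
$$
So the curves of genus at most $g$ have bounded degree, and they fall into finitely many classes modulo algebraic equivalence. The group of algebraically trivial cycles is divisible. Hence the image of $G_g(A)$ in $\CH_1(A)/2$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro main}]
Take $A$ as in Proposition \ref{threefold} and $n_0=n_A$. By Theorem \ref{intro general}, the subgroup of $Q_g(X_L)/2$ generated by the $z_C$ surjects onto $Q_g(A)/2$. This proves (a).

For (b), put $\Omega=\bigcup_M\C\ls{u^{1/M}}\ls{t^{1/M}}\subset L_\infty$. This field is algebraically closed and isomorphic to $\C$. Take $X=X_{0,\Omega}$ and $L=\Omega(\alpha_1,\ldots,\alpha_r,\beta)$, and apply Corollary \ref{relations}.

For the last assertion, repeat both arguments with $A$ a smooth plane cubic. Then $Q_0(A)/2=\Z/2$, and $n_A=5184$ by Proposition \ref{existence}.
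\end{proof}

\begin{prop}\label{invariance}
Let $V$ and $V'$ be stably birational smooth complex projective varieties. Then $Q_g(V_L)\cong Q_g(V'_L)$ for every $g$ and every field $L\supset\C$.
\end{prop}
\begin{proof}
By weak factorization \cite{akmw}, it suffices to treat a morphism $f:V'\to V$ which is either the projection from $V\times\PP^k$ or a blow-up with smooth center. In both cases the fibers of $f$ are projective spaces over the residue fields. So every integral curve on $V_L$ is the birational image of a curve on $V'_L$. Together with Lemma \ref{genus}, this shows that $f_*$ is surjective and maps $G_g(V'_L)$ onto $G_g(V_L)$. By the projective bundle and blow-up formulas \cite[3.3 and 6.7]{fulton}, the kernel of $f_*$ on $\CH_1$ is generated by lines in the fibers over closed points. These have genus $0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro cor}]
Under the assumption of (a), the degree gives an isomorphism $\CH_1(X_{\bar L})\cong\Z$ by \cite{tz}. A cycle of degree zero on $X_L$ therefore vanishes over a finite extension of $L$, so it is torsion. If the torsion subgroup were finite, then $\CH_1(X_L)/2$ would be finite, contrary to Theorem \ref{intro main}.

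For (b), let $V$ be a smooth cubic hypersurface. We have $Q_1(V_L)=0$. This is clear for a curve, follows from Proposition \ref{invariance} for a surface since cubic surfaces are rational, and follows from Theorem \ref{shen} in higher dimension. On the other hand $Q_1(X_L)\neq0$. So $X$ and $V$ are not stably birational, by Proposition \ref{invariance}.
\end{proof}

\end{document}
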